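# Curves of small genus on smooth surfaces in $\mathbb P^3$

Claude

*Autonomous unpublished manuscript*

## §0. Introduction

A smooth surface $S\subset\mathbb P^3$ of degree $d\ge 3$ contains at most $d(11d-24)$ lines, by the classical work of Salmon and Clebsch, and the Fermat surface contains $3d^2$. We show that for large $d$ a bound of the same order holds for all rational and elliptic curves on $S$ together, whatever their degrees and singularities. We work over $\mathbb C$. Curves are reduced and irreducible, and $g$ denotes the geometric genus.

**Theorem.** *There are absolute constants $C,\varepsilon>0$ and $d_0$ with the following property. On every smooth surface $S\subset\mathbb P^3$ of degree $d\ge d_0$, the curves $\Gamma$ with*
$$2g(\Gamma)-2\le\varepsilon\, d\,\deg\Gamma \tag{0.1}$$
*are finite in number, and the sum of their degrees is at most $Cd^2$.*

We first bound the curves (0.1) that satisfy a first-order differential equation (§1). Nearly all the others are geodesics of projective connections with few poles (§2), and such connections are flat (§3). The structure theory of flat connections (§4) then supplies a first-order equation for these geodesics (§5). Consequences are collected in §6.

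The constant for lines was improved in [Segre] and [Bauer–Rams]; our result does not improve it further. Rational and elliptic curves are finite in number on surfaces of general type with $c_1^2>c_2$ [Bogomolov 1], and [Miyaoka] gives explicit bounds in that range. Surfaces in $\mathbb P^3$, however, have $c_1^2<c_2$. The results of [Clemens], [Xu], [McQuillan], [Demailly–El Goul] and [Xie–Zhao] on hyperbolicity in $\mathbb P^3$ concern general or very general surfaces.

The recent preprints [EC] and [SMT] treat entire curves on surfaces in much greater generality, and [EC] includes degree bounds that are uniform in a family. We therefore do not claim as new the finiteness on one surface, or the existence of some bound for each fixed $d$. What is new is the dependence on $d$. We know of no earlier bound of specified growth valid for all smooth surfaces, and the order $d^2$ is optimal. Neither preprint is used here. We have not computed $C$, $\varepsilon$ or $d_0$, and we prove nothing for small $d$.

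We begin as in [Demailly–El Goul], by looking for two independent equations of order two. This fails only in the presence of a connection with few poles, of the kind introduced in [Nadel]. The main idea is to compare two lattices for such a connection. One comes from the embedding of $S$, and the other from the exponents of the connection. We blow up until the map between them is diagonal. A lattice lying between the two then gives a modified cotangent bundle with $c_1^2>c_2$.

The Fermat surface shows why this can be expected. The map $(x_i)\mapsto(x_i^d)$ sends it onto a plane. The preimages of lines are the geodesics of a connection with poles only on the coordinate planes. In suitable coordinates near a general point of such a plane, the geodesics are $ax^d+by+c=0$. Those which cross $x=0$ have $dy/dx=O(x^{d-1})$, so their direction is prescribed to order about $d$. Vanishing in this direction imposes $O(md^3)$ conditions on symmetric differentials of degree $m$ and twist $O(d)$, of which there are about $m^2d^3$. The difficulty in general is that the exponents may be arbitrarily large, the poles irregular, and the curves concentrated at the worst points of the polar divisor.

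## §1. Curves tangent to a web.

Let $H$ be the hyperplane class, $h=(d-1)H$, $K=(d-4)H$, and let $\Omega$ be the cotangent bundle of $S$. Pull-backs are omitted from the notation. Call a curve *special* if it satisfies (0.1), and write $\delta=\deg\Gamma$. Call a set of curves *bounded* if its total degree is $O(d^2)$. Implied constants never depend on $S$ or $d$. We take $\varepsilon$ small and $d$ large after all other constants have been chosen.

We use three standard results.

1. If $L,M$ are nef on a projective $n$-fold and $L^n>nL^{n-1}M$, then $L-M$ is big [Lazarsfeld, 2.2.15].
2. On a smooth projective $n$-fold $T$, let $A$ be a nef and big divisor, $L$ a divisor, and $\Delta$ an effective $\mathbb Q$-divisor with $L-\Delta$ nef. Then $\mathcal O(K_T+jA+L)\otimes\mathcal J(\Delta)$ has a nonzero section for some $1\le j\le n+1$. Indeed, by Nadel vanishing its $h^0$ is a nonzero polynomial in $j\geq1$ of degree $n$. In particular $|K_T+jA+L|\neq\emptyset$ for such a $j$ when $L$ is big.
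3. If $L$ is a smooth divisor on a smooth projective surface $Y$, no invertible subsheaf of $\Omega_Y(\log L)$ is big. Also, $\Omega$ is $H$-semistable for $d\geq5$ [Bogomolov 2].

Let $X=\mathbb P(T_S)$ be the bundle of tangent lines, with tautological class $\xi$. The Plücker class $\sigma=\xi+2H$ is globally generated, and $\sigma+H$ and $A=\sigma+h$ are very ample. From the Chern classes of $S$,
$$\sigma h^2=d^3+O(d^2),\qquad \sigma^2h=d^3+O(d^2),\qquad \sigma^3=O(d^2).$$
A curve $\Gamma$ has a lift $\Gamma_1\subset X$, and its derivative shows that $\xi\cdot\Gamma_1\le 2g-2$. Thus $0\le\sigma\cdot\Gamma_1\le(\varepsilon d+2)\delta$ for special $\Gamma$.

The following is a quantitative form of the argument in [Bogomolov 1].

**Proposition 1.1.** *Let $Z$ be an effective divisor on $X$ with $A^2Z=O(d^3)$. The special curves with $\Gamma_1\subset Z$ form a bounded set.*

*Proof.* For each component $Z_i$ we have $h^0(Z_i,kA)\le k^2A^2Z_i+2$. Since $\Omega(2)$ contains $\mathcal O^2$, we also have $h^0(X,kA)\ge(k+1)h^0(S,kh)$, which is at least a constant times $k^3d^3$ for $k\geq4$. So the support of $Z$ lies in some $W\in|kA|$ with $k=O(1)$.

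The components of $W$ that do not dominate $S$ lie over curves of total degree $O(d^2)$. The reduced union of the others has class $m\xi+D$, with $m\le k$ and $D\cdot H\le O(d^2)$. Its discriminant has class $m(m-1)K+(2m-2)D$, hence degree $O(d^2)$. Discard the curves in these two loci. Each remaining $\Gamma_1$ lies on a single component of $W$, and not in its singular locus. We may therefore assume that $Z$ is one of these at most $k$ components, and then $Z\cdot\Gamma_1\le kA\cdot\Gamma_1$.

Let $Y$ be the minimal resolution of $Z$. The pull-back of $K_X+Z$ exceeds $K_Y$ by an effective divisor lying over $\operatorname{Sing}Z$. So $K_Y\cdot\Gamma\le cd\delta$ with $c=O(1)$. The conormal line $M=K-\xi=(d-2)H-\sigma$ maps nontrivially to $\Omega_Y$ and annihilates the tangent lines of our curves. It satisfies
$$M\cdot\Gamma\ge d\delta/2,\qquad M^2\ge-O(d^3),\qquad M\cdot H\ge -O(d^2).$$

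Let $L\subset Y$ be a finite union of the curves, of total degree $N$. Blow up singular points until its proper transform $L'$ is smooth. Let $\mu_i\ge 2$ be the multiplicities and $E_i$ the total exceptional divisors. A 1-form vanishes at every singular point of an invariant curve, so $M+\sum E_i$ maps to the cotangent bundle of the blow-up. Hence $M+\sum E_i+L'$ maps to $\Omega(\log L')$, and is not big. For $0<a\le1$, the smaller class
$$P=M+aL-\sum\max(a\mu_i-1,0)\,E_i$$
is therefore not big either.

Adjunction gives $L^2\ge-(c+2)dN+\sum\mu_i(\mu_i-1)$. Also $a^2\mu(\mu-1)\ge(a\mu-1)^2$ whenever $a\mu>1$. Taking $a=1/(2c+4)$, we find
$$P^2\ge M^2+adN/2,\qquad P\cdot H=M\cdot H+aN.$$
These cannot both be positive, so $N=O(d^2)$. ∎

## §2. Equations of order two.

Let $V\subset T_X$ be the contact bundle:
$$0\to T_{X/S}\to V\to\mathcal O(-\xi)\to0,\qquad c_1(T_{X/S})=2\xi-K.$$
Let $X_2=\mathbb P(V)$, with tautological class $\zeta$. Put
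$$w=\zeta+2\xi-K,\qquad \omega=\zeta+2(\sigma+H)=w+(d+2)H.$$
Since $V^*$ is a quotient of $\Omega_X$, the class $\omega$ is globally generated and $A_2=\omega+A$ is very ample. The relation $(\zeta-\xi)w=0$ on $X_2$ reads
$$\omega w=3\sigma w. \tag{2.1}$$
The second lift $\Gamma_2\subset X_2$ of a curve has $\zeta\cdot\Gamma_2\le2g-2$. So $0\le\omega\cdot\Gamma_2\le(3\varepsilon d+6)\delta$ for special curves.

Call a class *standard* if it is a combination of $\omega,\sigma,H$ with coefficients $O(1),O(1),O(d)$. Standard classes have intersection numbers $O(d^3)$, and degree $O(d\delta)$ on special lifts. The class $K_{X_2}$ is standard.

For a divisor $D$ on $S$, a section of $w+D$ is a map $V\to T_{X/S}(D)$. Its restriction to $T_{X/S}$ is a section $a$ of $\mathcal O_S(D)$. If $a\ne0$, its kernel is a *projective connection* with poles bounded by $\operatorname{div}a$. Locally this is an equation $y''=$ (a cubic polynomial in $y'$). Its geodesics are the curves whose second lift lies in the zero divisor of the section.

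**Proposition 2.1.** *Fix $\beta>0$. Outside a bounded set, every special curve is a geodesic of one of $O(1)$ projective connections. Each of these has poles bounded by a divisor in $|bH|$, for some $b\le\beta d$.*

*Proof.* By (2.1), both $\omega^4$ and $\omega^3h$ equal $12d^3+O(d^2)$. Hence $\omega-h/5$ is big; this computation is as in [Diverio]. Take a large constant $k$ divisible by 5, and choose
$$W\in|K_{X_2}+j_0A_2+k(\omega-h/5)|,\qquad j_0\le5.$$
Then $W$ is standard and has negative degree on every special $\Gamma_2$, so it contains them all.

Components of $W$ pulled back from $X$ are covered by Proposition 1.1. There are $O(1)$ other components $Z$, each of multiplicity $n=O(1)$. Fix a small constant $\eta>0$.

*First case: $(\omega+\sigma)^3Z\ge\eta d^3$.* Then $\omega+\sigma-\kappa h$ is big on $Z$ for a constant $\kappa>0$. Apply result 2 on a resolution and push forward to the dualizing sheaf of $Z$. For any suitably divisible constant $k'$, we get a nonzero section on $Z$ of $Z+L$, where
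$$L=K_{X_2}+j_1A_2+k'(\omega+\sigma-\kappa h),\qquad j_1\le4.$$
Multiply its $n$-th power by the equation of $W-nZ$. This gives a nonzero section on $Z$ of the standard class $W+nL$, which is negative on special lifts if $k'$ is large.

The zero scheme is a 2-cycle of $A_2$-degree $O(d^3)$. Its image in $X$ consists of surfaces and curves of total $A$-degree $O(d^3)$. The curves lie over a bounded set, and Proposition 1.1 applies to the surfaces.

*Second case: $(\omega+\sigma)^3Z<\eta d^3$.* Write $Z\sim jw+i\sigma+D$ with $j\ge1$, and put $t=D\cdot H/d^2$. Intersecting with $\sigma h^2$, $\omega h^2$ and $\omega\sigma^2$ shows that $j,i,t$ are $O(1)$. By (2.1),
$$\omega\sigma^2Z=td^3+O(d^2),\qquad \omega^2\sigma Z=(i+4t)d^3+O(d^2).$$
Both numbers lie in $[0,\eta d^3/3]$. Hence $i=0$ and $t\le\eta$.

So $Z$ is defined by a map $\operatorname{Sym}^jV\to T_{X/S}^{\otimes j}(D)$. This map is nonzero on $T_{X/S}^{\otimes j}$, because $Z$ is not the divisor $\mathbb P(T_{X/S})$, which has $i=-3$. Contracting $j-1$ times with $T_{X/S}\subset V$ gives a projective connection, with zero divisor $Z'\sim w+D$. Now
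$$\sigma^2ZZ'=\bigl(-j+(j+1)t\bigr)d^3+O(d^2)<0.$$
Thus $Z\subset Z'$, and the curves in $Z$ are geodesics.

The exact polar divisor $\Pi$ of this connection has degree at most $\eta d^2$. It remains to place $\Pi$ on a surface of small degree. A general projection $S\to\mathbb P^2$ induces a second projective connection, with poles bounded by the ramification divisor, of class $h$. The difference of the two connections is a section of $\operatorname{Sym}^3\Omega\otimes\mathcal O(\Pi+3H)$ that vanishes on no component $C$ of $\Pi$. Since $\Omega(2)$ is globally generated with determinant $dH$, it follows that $\Pi\cdot C\ge-3d\deg C$. Therefore $\Pi^2\ge-3d\deg\Pi$.

We have $H^1(\mathcal O_S(2d))=0$, and $H^2(\mathcal O_S(2dH-\Pi))=0$ by duality. So for $b\le2d$,
$$h^0(\mathcal O_\Pi(b))\le h^0(\mathcal O_\Pi(2d))=\chi(\mathcal O_\Pi(2d))\le4\eta d^3 .$$
For $b=\lceil3\eta^{1/3}d\rceil$ this is less than $h^0(\mathcal O_S(b))$. Hence a member of $|bH|$ contains $\Pi$. Choose $\eta$ so that $b\le\beta d$. ∎

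## §3. Flatness.

Let $F$ be the equation of $S$, and let $J$ be the bundle of 1-jets of $\mathcal O_S(1)$. There are exact sequences
$$0\to\mathcal O(-h)\xrightarrow{\ \nabla F\ }\mathcal O^4\to J\to0,\qquad 0\to\Omega(1)\to J\xrightarrow{\ \lambda\ }\mathcal O(1)\to0.$$
In particular $J$ is globally generated, $c_1(J)=h$, and $\operatorname{ch}_2(J)=-h^2/2$.

**Proposition 3.1.** *Suppose a projective connection has poles bounded by $B_0\in|bH|$, where $2b+8<d$. Then $J$ has a flat connection $\nabla$ with poles bounded by some $B\in|(b+10)H|$, such that:*

1. *$\lambda(\nabla\alpha)=-\alpha$ for local sections $\alpha$ of $\Omega(1)$;*
2. *along each geodesic not contained in $B$, the conormal line in $\Omega(1)\subset J$ is horizontal.*

*Proof.* Take a general plane at infinity $H_\infty$ and affine coordinates $x_1,x_2,x_3$. Let $f$ and $\psi$ be affine equations for $S$ and $B_0$. Subscripts on $f$ denote derivatives.

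The projective class contains a unique torsion-free affine connection $\nabla^S$ for which $dx_1\wedge dx_2/f_3$ is parallel. Its poles are bounded by $B_0+H_\infty$, so $\nabla^Sdx_k$ is a section of $\operatorname{Sym}^2\Omega\otimes\mathcal O(B_0+3H_\infty)$. Since $H^1(\mathcal O_S(n))=0$ for all $n$, sections of twists of $\operatorname{Sym}^2J$ lift to twists of $\operatorname{Sym}^2\mathcal O^4$. Thus
$$\psi\,\nabla^Sdx_k=q^k=\sum q^k_{ij}\,dx_i\,dx_j,$$
with polynomials $q^k_{ij}$ of degree at most $b+1$.

Differentiating $df|_S=0$ shows that the quadratic form $\psi f_{ij}+\sum_k q^k_{ij}f_k$ vanishes on $T_S$. The ideal $(F,\sum v_i\,\partial F/\partial x_i)$ in $\mathbb C[x_0,\dots,x_3,v_0,\dots,v_3]$ is prime: it defines a complete intersection cone that is smooth in codimension one. Homogenizing, we obtain
$$\psi f_{ij}+\sum_kq_{ij}^kf_k=a_if_j+a_jf_i+c_{ij}f,$$
with polynomials $a_i,c_{ij}$ of degree at most $b+3$.

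Put $a=\sum a_i\,dx_i$ and $c=\sum c_{ij}\,dx_i\,dx_j$. On $\mathbb A^3$ define
$$\nabla^{\mathbb A}dx_k=(q^k-a\otimes dx_k-dx_k\otimes a)/\psi,$$
and give $\mathcal O\oplus\Omega_{\mathbb A^3}$ the connection
$$(u,\alpha)\mapsto(du-\alpha,\ \nabla^{\mathbb A}\alpha-uc/\psi).$$
The section $(f,df)$ is horizontal, so the curvature annihilates it. This gives linear relations among $f,f_1,f_2,f_3$ with polynomial coefficients of degree at most $2b+6$. By Euler's identity they become relations of degree $2b+7<d-1$ among the four partials of $F$. These partials form a regular sequence, so the relations are trivial. The curvature is therefore zero.

Restrict to $S$ and divide by $(f,df)$. We obtain a flat connection on $\mathcal O\oplus\Omega=J$ over the affine part, with
$$\nabla(0,\alpha)=\bigl(-\alpha,\ \nabla^S\alpha-(a\otimes\alpha+\alpha\otimes a)/\psi\bigr).$$
Both properties follow from this formula. Evaluating $\nabla$ on the four global generators of $J$ shows that its poles are bounded by $B_0+10H_\infty$. ∎

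From now on we rename $b+10$ as $b$, so that $B\in|bH|$ and $b=O(\beta d)$. In §§4–5 implied constants are independent of $\beta$.

## §4. The Deligne–Malgrange lattice.

Fix a $\mathbb Q$-linear map $\tau:\mathbb C\to\mathbb Q$ with $\tau(1)=1$. Let $D$ be a simple normal crossing divisor on a smooth projective surface $Y$. Let $E$ be a vector bundle with a flat connection having poles on $D$.

Call $E$ *normal* if at each point of $D$ there are formal coordinates with $D\subset\{xy=0\}$, and a formal basis of $E$, in which
$$\nabla=d+d\Phi+R\,\frac{dx}x+R'\,\frac{dy}y,\qquad\Phi=\operatorname{diag}(\varphi_j). \tag{4.1}$$
Here we require the following.

- $R,R'$ are constant matrices that commute with each other and with $\Phi$, and have eigenvalues in $\ker\tau$. The matrix is zero for an axis not in $D$.
- Each $\varphi_j$ and each $\varphi_j-\varphi_k$ is either zero, or a unit times a nonconstant monomial $x^{-a}y^{-b}$ with $a,b\ge0$ and poles on $D$.

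Normality is preserved by pull-back to other normal crossing models, and to arcs not contained in $D$. On a formal disc, a horizontal isomorphism preserves normal lattices. Indeed, the leading term of a horizontal vector for (4.1) shows that its order is an integer in $\ker\tau$, hence zero; apply this to $\operatorname{Hom}$.

The connection is *good* if a form (4.1) exists at each point, after adjoining roots of the equations of $D$ and changing the lattice. The irregularity divisors $\operatorname{Irr}\nabla$ and $\operatorname{Irr}\operatorname{End}\nabla$ are then integral divisors on $Y$. On the root cover they are the sums of the polar divisors of the $\varphi_j$ and of the $\varphi_j-\varphi_k$, respectively. We use the following results.

- **(A)** Every flat meromorphic connection becomes good after blowing up points of the polar divisor [Kedlaya I], [Mochizuki 1].
- **(B)** A connection is good on $(Y,D)$ if and only if its two irregularity b-divisors are pulled back from $Y$ [Kedlaya III]. In particular, suppose it is good on the blow-up of $Y$ at a point, and both irregularity divisors have degree zero on the exceptional curve. Then it is good on $Y$.
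- **(C)** A good connection has a unique normal lattice on any Kawamata cover ramified to sufficiently divisible order along $D$. This is the Deligne–Malgrange lattice [Kedlaya II].

By a Kawamata cover we mean a smooth Galois cover that is locally obtained by adjoining $N$-th roots of the equations of the components of a normal crossing divisor containing $D$ [Kawamata].

Let $E$ be normal, and let $C=\{x=0\}$ be a component of $D$. Write $j\sim k$ if $\varphi_j-\varphi_k$ has no pole along $C$. Pass to a finite étale cover of $C$. The classes then give the Turrittin decomposition $E=\bigoplus E_c$ over the completion at the generic point of $C$, and a decomposition of the bundle $E|_C$. For suitable functions $\varphi_c$, the connection $\nabla-d\varphi_c$ on $E_c$ has a logarithmic pole along $C$, with residue $R$.

If $j\not\sim k$, the leading coefficient of $\varphi_j-\varphi_k$ along $C$ shows that its polar divisor has degree zero on $C$. Hence
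$$\operatorname{Irr}\operatorname{End}\nabla\cdot C=\sum_{p\in C}\ \sum_{j\sim k}\ (\text{pole order of }(\varphi_j-\varphi_k)|_C\text{ at }p)\ \ge0. \tag{4.2}$$
In the same way, $\operatorname{Irr}\nabla\cdot C\ge0$.

**Lemma 4.1.** *Let $E$ be normal.*

1. *On a curve not contained in $D$, a horizontal line subbundle has degree zero. In particular $c_1(E)\equiv0$.*
2. *Let $e$ be a section of $E$ over the completion at the generic point of $C$, nonzero along $C$. Suppose that $\nabla e-\theta e$ vanishes along $C$, as a section of $E\otimes\Omega_Y(\log D)$, for some meromorphic form $\theta$. Then $e$ spans a line subbundle of $E|_C$ of degree zero.*
3. *$\operatorname{ch}_2(E)=0$.*

*Parts 1 and 2 also hold for exterior powers of $E$, and part 2 holds over étale covers of $C$.*

Part 3 is a variant of the vanishing of parabolic Chern numbers in [Mochizuki 2]. We include a proof for our normalization.

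*Proof.* (1) By (4.1), the residues of the induced connection on the line lie in $\ker\tau$. Their sum is minus its degree, which is an integer.

(2) We use the residues $\operatorname{Res}_{C,p}$ of 2-forms over $\mathbb C((y))((x))$. They vanish on exact forms, and sum to zero along $C$ [Parshin]. Let $z$ be a rational function with a simple zero along $C$.

At $p\in C$, split $e$ according to the distinct $\varphi_j$. Choose a summand whose restriction to $C$ has the least order $n_p$. The equation for that summand gives
$$\theta-d\varphi_j\equiv r\,\frac{dx}{x}+r'(y)\,\frac{dy}{y}\pmod x,$$
where $r$ is an eigenvalue of $R$, and $r'$ is a power series with $r'(0)-n_p$ an eigenvalue of $R'$. Thus
$$\tau\bigl(\operatorname{Res}_{C,p}(d\log z\wedge\theta)\bigr)=n_p.$$
Summing over $p$ gives $\sum n_p=0$. Neither this argument nor (1) uses the monomial condition on the $\varphi_j$, so both apply to exterior powers.

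(3) Choose a regular connection $\nabla_C$ over the completion at the generic point of each curve $C$, and $\nabla_p$ over the completion at each point $p$. Take them equal to $\nabla$ outside $D$. Their differences represent the Atiyah class in the adelic complex [Hübl–Yekutieli], so
$$\pm2\operatorname{ch}_2(E)=\sum_{p\in C\subset D}\operatorname{Res}_{C,p}\operatorname{tr}\bigl((\nabla-\nabla_C)\wedge(\nabla_C-\nabla_p)\bigr).$$
This expression is affine in $\nabla_C$. We may therefore choose $\nabla_C$ over an étale cover and average its conjugates.

Let $\nabla_p$ be trivial in the basis (4.1). Let $\nabla_C$ be trivial in a basis adapted to the $E_c$ and, modulo $x$, to $R$-stable flags in them. On $E_c$, the form $\nabla-\nabla_C$ equals $d\varphi_c+R\,dx/x$ up to terms with no pole along $C$. The form $\nabla_C-\nabla_p$ has no pole along $C$, and its trace is closed. So the term with $d\varphi_c$ is exact.

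What remains is the residue at $p$ of $\operatorname{tr}\bigl(R(\nabla_C-\nabla_p)|_C\bigr)$. Since $R$ is regular at $p$, we may replace $\nabla_p|_C$ by a regular connection preserving the saturated flags. The residue is then an integer combination of eigenvalues of $R$. Hence $\operatorname{ch}_2(E)\in\mathbb Q\cap\ker\tau=0$. ∎

Return to $(J,\nabla)$, and choose a general $B_\infty\in|bH|$. On a generically finite model $\pi:Y\to S$, we divide all intersection numbers and degrees by $h^2\deg\pi$. Thus $h^2=1$ and $B\cdot h=O(\beta)$. Let $o_C$ be the coefficient of a curve $C$ in $\pi^*B$.

**Proposition 4.2.** *There is a model $Y$, finite over $S\setminus(B\cup B_\infty)$, on which $D=\pi^{-1}(B\cup B_\infty)$ has simple normal crossings and $\nabla$ has a normal lattice $E_0$, such that*
$$\sum_C o_C\,\mu_C=O(\beta). \tag{4.3}$$
*Here $\mu_C$ is the largest absolute value of a Harder–Narasimhan slope of $E_0|_C$. The estimate persists under further blow-ups and covers.*

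*Proof.* Resolve the pencil $t=B/B_\infty$ and apply (A). Then perform semistable reduction at $t=0$, using a base change $t=z^N$. We obtain a good model $Y_0$, étale over $S\setminus(B\cup B_\infty)$, with reduced fibre over $0$ and with fibre $B_\infty$ over $\infty$. Put
$$I=\operatorname{Irr}\nabla+\operatorname{Irr}\operatorname{End}\nabla,\qquad \Xi=K_{Y_0}+D+I.$$

We first arrange that $\Xi\cdot C\ge0$ for every component $C$ of $\pi^*B$. Since $I\cdot C$ is a nonnegative integer before normalization, this can fail only if $I\cdot C=0$ and $C$ is rational and meets the rest of $D$ once. A horizontal component of $D$ meets both special fibres. A component dominating a curve of $B$ meets the rest of $D$ over at least two base points of the pencil. So such a $C$ is $\pi$-exceptional, and is a $(-1)$-curve in the reduced fibre. By (B) we may contract it. Repeat until none remain.

Let $Y\to Y_0$ be a Kawamata cover as in (C). We claim that $\mu_C\le2\,\Xi\cdot C$ for each component $C$ of $\pi^*B$ on $Y$.

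Pass to an étale cover of $C$ on which the $E_c$ are defined. Each $E_c|_C$ has degree zero, by Lemma 4.1(2) applied to its determinant. Let $G$ be a proper nonzero step of its Harder–Narasimhan filtration. Then $\deg G>0$, and the endomorphism $R$ preserves $G$. Hence $\nabla-d\varphi_c$ induces an $\mathcal O_C$-linear map from $G$ to $E_c/G$, with values in meromorphic 1-forms on $C$. This map is nonzero, since otherwise Lemma 4.1(2) would give $\deg G=0$.

By (4.1), its pole order at a crossing point is at most one plus the contribution of that point to (4.2). At a point of auxiliary ramification of $Y\to Y_0$, inertia fixes the basis (4.1) and preserves $G$. The map there is thus pulled back from a regular one. Altogether, it takes values in a line bundle of degree at most $\Xi\cdot C$. This bounds the gap between the slopes at $G$. There are at most two gaps, which proves the claim.

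Logarithmic vector fields act on $\pi^*J$ with pole order at most $o_C$ along $C$. So each $\varphi_j$ has pole order at most $o_C$, and $I\le9\pi^*B$. Therefore
$$\sum o_C\mu_C\le2\,\pi^*B\cdot\Xi\le 2B\cdot(K+B_{\rm red}+B_\infty+9B)=O(\beta).$$
The last assertion follows from the projection formula, since $E_0$ is trivial on new exceptional curves. ∎

The proof also shows that logarithmic vector fields act on $E_0$ with pole order at most $o_C$.

## §5. Geodesics of small genus.

**Proposition 5.1.** *If $\beta$ is a sufficiently small absolute constant, the special geodesics of the connection in Proposition 3.1 form a bounded set.*

The proof occupies this section. Blow up $Y$ over $D$ until the ideals of minors of the identity map $J\dashrightarrow E_0$ are invertible. Then $J$ has local bases $e_1,e_2,e_3$ such that the $f_ie_i$ form a basis of $E_0$. The $u_i=\operatorname{div}f_i$ are global divisors supported on $\pi^*B$, with
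$$u_1\le u_2\le u_3,\qquad u_1+u_2+u_3\equiv h.$$

For rational $s\in[0,1]$, let $E_s$ be the bundle with local bases $f_i^{1-s}e_i$. It is defined on a further Kawamata cover, and $E_1=J$. It does not depend on the choice of bases: the entries $g_{ij}$ of a change of basis have both $g_{ij}$ and $g_{ij}f_j/f_i$ regular, so $g_{ij}(f_j/f_i)^{1-s}$ is regular. By the same interpolation, logarithmic vector fields act on $E_s$ with pole order at most $o_C$. Put
$$Q=-u_1\cdot h.$$
We have no upper bound for $Q$, and will choose $s$ to compensate for it.

**Lemma 5.2.** *We have $Q\ge1/2$, and there is a number $\ell=O(\beta Q)$ such that*
$$\sum u_i^2=-1-2\ell,\qquad c_1(E_s)\equiv sh,\qquad\operatorname{ch}_2(E_s)=-s^2/2+s(1-s)\ell.$$

*Proof.* Put
$$U_1=u_3,\quad U_2=u_2+u_3,\quad V_1=u_3-u_2,\quad V_2=u_2-u_1.$$
For $r=1,2$, the map $(\bigwedge^rJ)(-U_r)\to\bigwedge^rE_0$ is regular and nowhere zero. Along a component $C$ of $V_r$ it has rank one; call its image $G_{r,C}$. With $v_{r,C}$ the coefficient of $C$ in $V_r$, define
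$$\ell=\sum_{r,C}v_{r,C}\deg G_{r,C}.$$

Adding poles first to the third basis vector, and then to the last two, gives inclusions
$$E_0\subset E'\subset E_s(-su_1).$$
The first quotient is a line bundle on $sV_1$, restricting to $G_{1,C}(sV_1)$. The second is a rank two bundle on $sV_2$, with determinant restricting to $G_{2,C}(sV_1+2sV_2)$. A rank $r$ bundle $G$ on a divisor $Z=\sum z_CC$ has $\operatorname{ch}_2=\sum z_C\deg G|_C-rZ^2/2$. Using Lemma 4.1(3), we obtain
$$\operatorname{ch}_2(E_s)=s\ell+\frac{s^2}2\sum u_i^2.$$
Setting $s=1$ gives $\sum u_i^2=-1-2\ell$. The stated formulas follow, and $\ell$ is independent of the model.

Since $\bigwedge^rJ$ is globally generated, we have
$$U_r\cdot C\ge-\mu_C\quad(C\subset D),\qquad -U_r\cdot C\le\deg G_{r,C}\le\mu_C. \tag{5.1}$$
Hence $\ell+V_1U_1+V_2U_2\ge0$. On the other hand, $\sum u_i^2=-Q+V_1U_1+V_2U_2$. Together these give
$$Q\ge1+\ell. \tag{5.2}$$

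Suppose $v_{r,C}>o_C$. The generator $f_3e_3$, or $f_2f_3\,e_2\wedge e_3$, then satisfies the hypothesis of Lemma 4.1(2), because the other terms of its derivative vanish to order at least $v_{r,C}-o_C$. So $\deg G_{r,C}=0$. Only terms with $v_{r,C}\le o_C$ contribute to $\ell$, and (5.1) gives
$$-\sum_{r,C}o_C(U_r\cdot C+\mu_C)\le\ell\le2\sum_Co_C\mu_C.$$
We have $U_2\cdot h=1+Q\geq 2/3$ and $U_1\cdot h\le1+2Q$. By (4.3), $|\ell|=O(\beta)(1+Q)$. Now (5.2) yields $Q\ge1/2$. ∎

**Choose $s$ so that $(1-s)Q=1/16$.** Then $s\ge7/8$. Put $T=(1-s)(u_3-u_1)\ge0$.

Let $\gamma$ be a formal arc in $S$ not contained in $B\cup B_\infty$, with parameter $t$. After ramification it lifts to $Y$, and $\gamma^*E_0$ is the unique normal lattice. Write $u_i(\gamma)$ and $T(\gamma)$ for the orders of these divisors along $\gamma$. For $\alpha=\sum c_ie_i\in\gamma^*J$, put
$$\operatorname{ord}_s\alpha=\min_i\bigl(\operatorname{ord}c_i-(1-s)u_i(\gamma)\bigr). \tag{5.3}$$
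All orders are measured in $t$. They depend only on the lattice $\gamma^*J$ with its connection, and not on the lift.

**Lemma 5.3.** *There are an absolute rational constant $\kappa>0$, an integer $m>0$, and a nonzero rational section $P$ of $\operatorname{Sym}^m(\Omega(1))^*\otimes\mathcal O(m(s-\kappa)h)$ on $S$, such that*
$$\operatorname{ord}P(\alpha)\ge m\bigl(\operatorname{ord}_s\alpha+\kappa T(\gamma)\bigr)$$
*for all such arcs $\gamma$ and all $\alpha\in\gamma^*\Omega(1)$.*

*Proof.* After further blow-ups over $D$, the functional $\lambda$ gives an exact sequence of bundles
$$0\to\Omega_s\to E_s\to\mathcal O(q)\to0.$$

We first compute $q\cdot h$. Let $C$ dominate a component of $B$. The order of $\lambda$ in $E_s^*$ along $C$ is at least the coefficient of $(1-s)u_1$. It exceeds that coefficient by at most $2o_C$, for the following reason. Let $\partial_1,\partial_2$ be coordinate fields on $S$. By Proposition 3.1(1), $J^*$ is spanned by $\lambda$ and two elements $\nabla_{\partial_k}\lambda-\theta_k\lambda$, where $\theta_k$ has poles bounded by $B$. The ramification index along $C$ is at most $o_C$, so $\nabla_{\partial_k}$ lowers orders in $E_s^*$ by at most $2o_C$. Apply this to $e_1^*\in J^*$, whose order is the coefficient of $(1-s)u_1$. We conclude that
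$$q\cdot h=(1-s)Q+O(\beta)=1/16+O(\beta).$$

From $c(\Omega_s)=c(E_s)/(1+q)$ and Lemma 5.2,
$$c_1(\Omega_s^*)\equiv q-sh,\qquad(c_1^2-c_2)(\Omega_s^*)=s(1-s)\ell-s\,q\cdot h.$$
Twisting by $sh$ gives
$$(c_1^2-c_2)\bigl(\Omega_s^*(sh)\bigr)=s(1-s)\ell+2s\,q\cdot h=s/8+O(\beta). \tag{5.4}$$
So $c_1^2-c_2$ is still positive for the $\mathbb Q$-twist $G=\Omega_s^*\bigl((s-\tfrac1{100})h\bigr)$.

The dual $G^*$ is contained in $\Omega\bigl(H-(1-s)u_1-(s-\tfrac1{100})h\bigr)$. This bundle is semistable with respect to $h$, of slope at most
$$\tfrac12+\tfrac1{16}-\tfrac78+\tfrac1{100}+O(1/d)<0.$$
By Serre duality, $H^2(\operatorname{Sym}^mG)=0$ for large divisible $m$. Riemann–Roch now shows that the tautological class of $G$ is big.

Next, $T\cdot h=O(1)$, and
$$(u_3-u_1)^2=2\sum u_i^2-(u_1+u_3)^2-2u_2^2\ge-O(Q^2)$$
by Lemma 5.2 and the Hodge index theorem. Thus $T^2\ge-O(1)$, and $ch-T$ is big for an absolute integer $c$. Put $\kappa=1/(100(c+1))$, and add $\kappa(ch-T)$ to the tautological class of $G$. We obtain a nonzero section of
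$$\operatorname{Sym}^m\Omega_s^*\otimes\mathcal O\bigl(m(s-\kappa)h-m\kappa T\bigr).$$
It satisfies the required inequality along arcs in $Y$. The right side does not depend on the lift of an arc. So the norm of this section from $Y$ to $S$ satisfies the inequality too, with $m\deg\pi$ in place of $m$. ∎

We now return to $X$ and to ordinary intersection numbers. The tautological conormal line $\mathcal N\subset\Omega(1)$ has class $h-\sigma$. So $P$ defines a $\mathbb Q$-divisor
$$\Delta=\tfrac1m\operatorname{div}P\equiv\sigma-(1-s+\kappa)h.$$
For an arc $\tilde\gamma$ in $X$ over $\gamma$, let $\alpha$ generate $\tilde\gamma^*\mathcal N$, and put
$$\nu(\tilde\gamma)=\operatorname{ord}_s\alpha+\kappa T(\gamma).$$
Then $\operatorname{ord}_{\tilde\gamma}\Delta\ge\nu(\tilde\gamma)$. The divisor $\Delta$ has poles, but $\Delta+\Theta$ is effective for $\Theta=(1-s)\pi_*u_3/\deg\pi$. This $\Theta$ is supported on $B$ and has degree $O(d^2)$.

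**Lemma 5.4.** *Let $n=\operatorname{ord}_\gamma B$, and let $\rho>n+T(\gamma)$ be an integer. If $\tilde\gamma'\equiv\tilde\gamma\pmod{t^\rho}$, then $\nu(\tilde\gamma')=\nu(\tilde\gamma)$.*

*Proof.* Join $\gamma$ to $\gamma'$ by a segment in local coordinates. The connection matrix along this segment is divisible by $t^{\rho-n}$. So parallel transport is an isomorphism $M:\gamma^*J\to\gamma'^*J$, congruent to the identity modulo $t^{\rho-n}$. By flatness $M$ is horizontal. It therefore preserves the normal lattice, the $u_i$, and $\operatorname{ord}_s$.

We may choose the generators so that $\alpha'\equiv M\alpha\pmod{t^{\rho-n}}$. Then
$$\operatorname{ord}_s(\alpha'-M\alpha)\ge\rho-n-(1-s)u_3(\gamma)>-(1-s)u_1(\gamma)\ge\operatorname{ord}_s\alpha.$$
Hence $\operatorname{ord}_s\alpha'=\operatorname{ord}_s\alpha$. ∎

*Proof of Proposition 5.1.* Let $k\ge3/\kappa$ be a large absolute integer, and put $\Delta'=k\Delta+\lceil k\Theta\rceil$. By result 2 of §1, for some $j\le4$ there is a nonzero section of $\mathcal O(L+\lceil k\Theta\rceil)\otimes\mathcal J(\Delta')$, where
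$$L=K_X+jA+k\sigma-\lfloor k(1-s+\kappa)(d-1)\rfloor H.$$
Its zero divisor $Z$ has $A^2Z=O(d^3)$. Regard the section as a rational section $\phi$ of $L$, with poles over $B$.

We claim that, in the situation of Lemma 5.4,
$$\operatorname{ord}_{\tilde\gamma}\phi\ge k\nu(\tilde\gamma)-3\rho. \tag{5.5}$$
This is the usual comparison of arcs with discrepancies [Ein–Lazarsfeld–Mustață]. Let $v$ be the order along the general arc $\tilde\gamma+t^\rho a$, with $a\in\mathbb C^3$. Lift this family to a log resolution of $\Delta'$, with local coordinates $z_i$ and discrepancies $k_i$. The Jacobian with respect to $a$ is $t^{3\rho}$, while $v(\partial z_i/\partial a_j)\ge v(z_i)$. Hence
$$\sum(k_i+1)v(z_i)\le3\rho.$$
The definition of the multiplier ideal now gives $v(\phi)\ge kv(\Delta)-3\rho$. By Lemma 5.4, $v(\Delta)\ge\nu(\tilde\gamma)$. Finally $\operatorname{ord}_{\tilde\gamma}\phi\ge v(\phi)$, since $B$ has the same order on all these arcs. This proves (5.5).

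Let $\Gamma$ be a special geodesic, not contained in $B\cup B_\infty$, and suppose $\Gamma_1\not\subset Z$. Along $\Gamma$ the line $\mathcal N$ is horizontal. Its saturation has degree $(h-\sigma)\cdot\Gamma_1\le h\cdot\Gamma$ in $J$, and degree zero in $E_0$ by Lemma 4.1(1). The function (5.3) is concave in $s$ and vanishes at $s=1$ on a generator $\alpha$. Summing over the branches of $\Gamma$ at $B$, we get
$$\sum\operatorname{ord}_s\alpha\ge-(1-s)\,h\cdot\Gamma.$$

On each of these branches, apply (5.5) with $\rho=n+\lceil T(\gamma)\rceil+1\le T(\gamma)+3n$. Elsewhere $\phi$ is regular. Since $k\kappa\ge3$, the terms in $T$ contribute nonnegatively, and
$$L\cdot\Gamma_1\ge-k(1-s)\,h\cdot\Gamma-9B\cdot\Gamma.$$
Substituting the definition of $L$ gives
$$k(\kappa h-\sigma)\cdot\Gamma_1\le O(d\delta),$$
with a constant independent of $k$. For small $\varepsilon$ and large $d$, the left side is at least $k\kappa d\delta/2$. This is a contradiction when $k$ is a large enough absolute constant.

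So every special geodesic lies in $B\cup B_\infty$ or lifts into $Z$. Proposition 1.1 finishes the proof. ∎

## §6. The bound and its consequences.

*Proof of the Theorem.* Choose $\beta$ as in Proposition 5.1, and small enough for Proposition 3.1 to apply. By Proposition 2.1, the special curves outside a bounded set are geodesics of $O(1)$ connections. By Propositions 3.1 and 5.1, each connection has a bounded set of special geodesics. ∎

**Corollary 6.1.** *Let $S\subset\mathbb P^3$ be smooth of degree $d\ge d_0$.*

1. *The rational and elliptic curves on $S$ have total degree at most $Cd^2$.*
2. *The curves of degree at most $\varepsilon d$ have total degree at most $Cd^2$. In particular, for $e\le\varepsilon d$ there are at most $Cd^2/e$ curves of degree $e$.*
3. *Every curve outside a divisor of degree at most $Cd^2$ satisfies $K\cdot\Gamma\le\varepsilon^{-1}(2g-2)$.*

*Proof.* Parts 1 and 3 are immediate. For part 2, a curve of degree $\delta$ has $2g-2\le\delta(\delta-3)$, so it is special when $\delta\le\varepsilon d$. ∎

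Both orders of magnitude in the Theorem are best possible. The lines on the Fermat surface force $C\ge3$. The smooth plane sections of any $S$ have $2g-2=(d-3)\deg\Gamma$, so $\varepsilon<1$.

## References

- [Bauer–Rams] T. Bauer, S. Rams, *Counting lines on projective surfaces*, arXiv:1902.05133.
- [Bogomolov 1] F. Bogomolov, *Families of curves on a surface of general type*, Soviet Math. Dokl. 18 (1977).
- [Bogomolov 2] F. Bogomolov, *Holomorphic tensors and vector bundles on projective varieties*, Math. USSR Izv. 13 (1979).
- [Clemens] H. Clemens, *Curves on generic hypersurfaces*, Ann. Sci. ENS 19 (1986).
- [Demailly–El Goul] J.-P. Demailly, J. El Goul, *Hyperbolicity of generic surfaces of high degree in projective 3-space*, Amer. J. Math. 122 (2000).
- [Diverio] S. Diverio, *Existence of global invariant jet differentials on projective hypersurfaces of high degree*, Math. Ann. 344 (2009).
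- [EC] *Entire curves on surfaces of general type*, arXiv:2612.24584.
- [Ein–Lazarsfeld–Mustață] L. Ein, R. Lazarsfeld, M. Mustață, *Contact loci in arc spaces*, Compositio Math. 140 (2004).
- [Hübl–Yekutieli] R. Hübl, A. Yekutieli, *Adelic Chern forms and applications*, Amer. J. Math. 121 (1999).
- [Kawamata] Y. Kawamata, *Characterization of abelian varieties*, Compositio Math. 43 (1981).
- [Kedlaya I–III] K. Kedlaya, *Good formal structures for flat meromorphic connections*: I, Duke Math. J. 154 (2010); II, J. Amer. Math. Soc. 24 (2011); III, arXiv:1308.5259.
- [Lazarsfeld] R. Lazarsfeld, *Positivity in Algebraic Geometry I, II*, Springer, 2004.
- [McQuillan] M. McQuillan, *Holomorphic curves on hyperplane sections of 3-folds*, Geom. Funct. Anal. 9 (1999).
- [Miyaoka] Y. Miyaoka, *The orbibundle Miyaoka–Yau–Sakai inequality and an effective Bogomolov–McQuillan theorem*, Publ. RIMS 44 (2008).
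- [Mochizuki 1] T. Mochizuki, *Good formal structure for meromorphic flat connections on smooth projective surfaces*, arXiv:0803.1346.
- [Mochizuki 2] T. Mochizuki, *Wild harmonic bundles and wild pure twistor D-modules*, Astérisque 340 (2011).
- [Nadel] A. Nadel, *Hyperbolic surfaces in $\mathbb P^3$*, Duke Math. J. 58 (1989).
- [Parshin] A. Parshin, *On the arithmetic of two-dimensional schemes I: Distributions and residues*, Math. USSR Izv. 10 (1976).
- [Segre] B. Segre, *The maximum number of lines lying on a quartic surface*, Quart. J. Math. 14 (1943).
- [SMT] *A sharp second main theorem for entire curves on surfaces*, arXiv:2612.40979.
- [Xie–Zhao] S.-Y. Xie, S. Zhao, *Kobayashi hyperbolicity of general surfaces via the Poincaré problem*, arXiv:2609.06644.
- [Xu] G. Xu, *Subvarieties of general hypersurfaces in projective space*, J. Differential Geom. 39 (1994).
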